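\documentclass[11pt,leqno]{article}
\usepackage{amssymb,latexsym,amsmath,theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
{\theorembodyfont{\rmfamily} \newtheorem{definition}{Definition}}
\newenvironment{pf}[1][Proof]{{\flushleft\it #1}\quad}{\quad$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\im}{\mathop{\rm Im}}
\newcommand{\hs}{\nabla^2_0}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\ip}[1]{\langle #1\rangle}
\title{Non-isothermic Willmore Surfaces\\ of Every Knot Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{\centering Introduction}

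Blaschke \cite{blaschke} found two non-trivial ways in which the envelopes of a
sphere congruence in $S^3$ can correspond conformally: they form a Darboux pair
of isothermic surfaces, or a pair of dual Willmore surfaces. Ma \cite{ma} proved
the same alternative in $S^n$, with S-Willmore surfaces in the second case.
By Thomsen's theorem (see \cite[Ch.~3]{jeromin}), the surfaces in $S^3$
belonging to both classes are locally the M\"obius images of minimal surfaces in
space forms. These are very special among local Willmore surfaces, but it has
been hard to find \emph{closed} examples of any other kind. Understanding them
is named as a major problem in the survey \cite[\S II.1.1]{lmr}. We take up the
following form of it.

\medskip
{\bf Problem:}
\textit{Are there closed embedded Willmore surfaces of genus greater than one in
$S^3$ which are not isothermic? Can they be knotted?}
\medskip

Three classical results, due to Bryant \cite{bryant}, Pinkall \cite{pinkall} and
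Lawson \cite{lawson2} respectively, form the background.

\begin{theorem}
An embedded Willmore sphere in $S^3$ is round. There are embedded Willmore tori
which are not M\"obius equivalent to minimal surfaces. A closed embedded minimal
surface in $S^3$ is unknotted, that is, it bounds two handlebodies.
\end{theorem}

Further tori were found in \cite{fp,bb}. In higher genus there are the minimizers
of \cite{simon,bk}, but these are expected to be Lawson's minimal surfaces
\cite{kusner}. To our knowledge, no closed immersed Willmore surface of genus at
least two in $S^3$ has been shown to be non-isothermic, and no knotted embedded
Willmore surface has been found in any genus. We answer both questions, for all
knots and all large genera.

\begin{theorem}\label{main}
Let $K\subset S^3$ be a smooth knot, possibly trivial. For every sufficiently
large $g$ there is a closed embedded Willmore surface $\Sigma\subset S^3$ of
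genus $g$ such that\\
\hspace*{3mm} 1. $\Sigma$ is isotopic to a tube around $K$ with $g-1$ trivial
handles added;\\
\hspace*{3mm} 2. no open part of $\Sigma$ is isothermic, or M\"obius equivalent
to a minimal surface in $\R^3$, $S^3$ or $H^3$.
\end{theorem}

One side of $\Sigma$ has as fundamental group the free product of
$\pi_1(S^3\setminus K)$ with a free group of rank $g-1$. By the uniqueness of free
product decompositions we get

\begin{corollary}
Lawson's unknottedness theorem fails for Willmore surfaces. The number of isotopy
classes containing an embedded Willmore surface of genus $g$ tends to infinity
with $g$.
\end{corollary}

The surface is close to a necklace of about $g^{1/3}$ round spheres, in which
neighbours meet orthogonally. Each circle of intersection is replaced by the
corresponding part of a M\"obius image of Lawson's surface $\xi_{N-1,1}$, with
$N\approx g^{2/3}$. No symmetry is imposed. Neighbouring Lawson surfaces interact
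through an exponentially small energy, whose leading term is a Bessel function.
Since this function oscillates, every link of the necklace can carry a given
force in infinitely many ways. We use these choices to steer the necklace along
the knot.

The general scheme of gluing and balancing is that of Kapouleas (see
\cite{kapouleas}). Computing the energy of a joint from biharmonic functions
goes back to Bauer and Kuwert \cite{bk}. The steering uses the rapid switching
familiar from control theory and convex integration.

Section~1 describes the building blocks and computes the interaction of a pair of
them. In Section~2 we state a reduction to finite dimensions, solve the reduced
problem and deduce Theorem~\ref{main}. The reduction is proved in Section~3. It
rests on a quantitative stability estimate for Lawson's surfaces, which is proved
in the appendix.

\section{Building blocks in conformal geometry}

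\subsection{Light-cone model and the Willmore functional}

Points of $S^3=\R^3\cup\{\infty\}$ are null lines in $\R^{4,1}$, and spheres are
space-like lines. Let $G$ be the group of orientation preserving M\"obius
transformations. Its Lie algebra $\g\cong\Lambda^2\R^{4,1}$ consists of the
conformal Killing fields, and $\Ad$ is the push-forward. We write
$$
\sP=\sqrt2\,e_1,\qquad \sR=e_1\times x,\qquad
\sK_b=\tfrac12|x|^2b-\ip{b,x}x\quad(b\in\R^3),
$$
and $\tau=\exp\sP$, $R_\theta=\exp\theta\sR$. The invariant symmetric form on $\g$
is normalized by $(X,\sK_b)=\ip{X(0),b}$.

Willmore surfaces are the critical points of $W=\frac12\int|A_0|^2$, where $A_0$
is the trace-free second fundamental form. They are real analytic. The integrand
is M\"obius invariant. For the graph of a small function $u$ over a piece of a
sphere or plane it is $\frac12|\hs u|^2$ plus higher order terms, $\hs$ being the
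trace-free Hessian. The kernel of $\hs$ on a connected domain is the 4-dimensional
space of normal parts $X^\perp$, $X\in\g$.

Throughout, $N$ is a large integer, and $c,C$ are positive constants independent
of $N$. We write $A\lesssim B$ for $A\le N^CB$. A quantity is $O^*(B)$ if it and
each of its derivatives, with respect to position and parameters, is $\lesssim B$.
The exponent may depend on the order of the derivative.

\subsection{Lawson surfaces of large genus}

On the unit sphere of $\C^2$ use coordinates $z=e^{\ii s}\cos r$ and
$w=x_1+\ii x_2$, so that $r$ is the distance from the circle $\{w=0\}$. Let
$\xi_N$ denote Lawson's embedded minimal surface $\xi_{N-1,1}$ of genus $N-1$
\cite{lawson1}. In a suitable position it has the following known properties.
\begin{itemize}
\item[(a)] It contains the great circles $\{x_1x_2=0=\im z^N\}$. It is invariant
under the half-turns about them, and under the reflections
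$x_1\leftrightarrow x_2$, $x_1\leftrightarrow-x_2$ and $s\mapsto\pm\pi/N-s$. These
reflections preserve its sides \cite{lawson1,kw1}.
\item[(b)] Its area is less than $8\pi$ \cite{kusner}.
\item[(c)] Magnified by the factor $N$ at $(1,0)$, it converges smoothly on compact
sets to Scherk's surface $\mathcal S=\{\sinh x_1\sinh x_2=\sin x_3\}$
\cite{hht1,chht}; see also \cite{kw2}.
\end{itemize}
The set $\{x_1x_2=0\}$ consists of four hemispheres. On each of them
$Z=e^{\ii s}\tan(\frac\pi4-\frac r2)$ is a conformal coordinate onto the unit disc.
Put $\rho=-N\log|Z|$, so that $\sin r=\tanh(\rho/N)$.

\begin{proposition}\label{wing}
There is $\rho_0$ such that, for large $N$, the surface $\xi_N$ consists of a core
contained in $\{r\le2\rho_0/N\}$ and four \emph{wings}. Each wing is the normal
graph of a function $f$ over $\{\rho\ge\rho_0\}$ in a hemisphere, and
\begin{equation}\label{wingeq}
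Nf=c_N\Big(1+\frac{\sin r}{N}\Big)\im Z^N+O(e^{-2\rho}),\qquad c_N\to\pm2 .
\end{equation}
The estimate may be differentiated in the coordinates $(\rho,Ns)$.
\end{proposition}

\begin{pf}
Take points of $\xi_N$ with $r\to0$ and $Nr\to\infty$, and magnify by $1/r$. A limit
varifold is stationary and integral. Its support contains two planes by (a), and its
density at infinity is at most $2$ by (b) and monotonicity. So it is these planes
with multiplicity one. In the same way $\xi_N$ itself tends to the two great
spheres. Allard's theorem gives the four graphs, with $|f|+|\nabla f|$ as small as we
like if $\rho_0$ is large.

By (a), $f$ is odd across the meridians $s\in\pi\mathbb Z/N$ and even across their
bisectors. In particular $|f|\le C/N$. Read the minimal surface equation as a
homogeneous linear equation for $f$ with principal part close to $\Delta$. On the
thin sector $0\le Ns\le\pi$, the function $e^{-\rho/2}\cos\frac34(Ns-\frac\pi2)$ is a
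supersolution. Hence $Nf=O(e^{-\rho/2})$, with derivatives. The equation has the form
$\Delta f+2f=$ cubic terms, and only the modes $\sin nNs$ with $n$ odd occur. For
$n=1$ the regular solution of $\Delta f+2f=0$ is the one shown in (\ref{wingeq}).
Separation of variables gives (\ref{wingeq}) with remainder $O(e^{-5\rho/4})$, and
repeating this step gives $O(e^{-2\rho})$. Finally, $x_2\sim2e^{-x_1}\sin x_3$ on
$\mathcal S$, so $c_N\to\pm2$ by (c).
\end{pf}

Thus $\xi_N$ has bounded geometry at the scale $1/N$, and a tubular neighbourhood of
width $c/N$. With $L=-\Delta-|A|^2-2$, the second variation of $W$ at $\xi_N$ is
\cite{weiner}
$$Q(u)=\frac12\int Lu\,(Lu+2u).$$
Its null space contains $\mathcal N=\{X^\perp:X\in\g\}$. The next statement is proved
in the appendix.

\begin{proposition}\label{stable}
On $\xi_N$ we have $|X|\lesssim\|X^\perp\|_{L^2}$ for $X\in\g$. Let $\eta>0$, and let $D$
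be a compact subset of the four open hemispheres. For large $N$, every $u$ which is
$L^2$-orthogonal to $\mathcal N$ satisfies
$$
\|u\|_{H^2}^2\lesssim Q(u),\qquad (1-\eta)\int_D|\hs u|^2\le Q(u).
$$
\end{proposition}

\subsection{Pair of Lawson surfaces on one sphere}\label{pair}

Let $S$ be the unit sphere of $\R^3$. It meets $\tau S$ orthogonally. Fix a M\"obius map
which takes the two great spheres to $S$ and $\tau S$, and the rotations of $z$ to the
$R_\theta$. Let $\Xi_N\subset\R^3$ be the image of $\xi_N$.

Use a M\"obius chart in which $S$ is the plane $\C$, with coordinate
$\zeta=(x_2+\ii x_3)/(1-x_1)$. The connected stabilizer $G_S$ of $S$ acts as
${\rm PSL}(2,\C)$. Its Lie algebra consists of the fields
$$X_a=\tfrac12b+\sK_b+\omega\times x,\qquad a=b+\ii\omega\in\C^3 .$$
At the point $\zeta=e^{\ii\theta}$ of the equator one computes
\begin{equation}\label{xlog}
X_a\log\zeta=a_1+\ii(a_3\cos\theta-a_2\sin\theta).
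\end{equation}
Put
$$q=\sqrt2-1,\qquad \e=q^{2N},\qquad |\zeta|=q^{-\ell},$$
so that $S\cap\tau^{\pm1}S=\{\ell=\pm1\}$.

Let $N_\pm\in\{N,N+1\}$, and let $\gamma\in G_S$ be within distance $C/N$ of the group
$\{R_\theta\}$. The surfaces $\gamma\Xi_{N_+}$ and $\tau^{-1}\Xi_{N_-}$ have wings over
$\{\ell\le\frac56\}$ and $\{\ell\ge-\frac56\}$ respectively. On $|\ell|\le\frac56$ these are
graphs of functions $u_\pm=O^*(\e^{(1\mp\ell)/2})$. Fix a cut-off function $\chi_+(\ell)$
equal to $1$ for $\ell\ge-\frac12$ and to $0$ for $\ell\le-\frac23$, and let
$\chi_-(\ell)=\chi_+(-\ell)$. To \emph{join} the two surfaces means to delete the parts of
these wings over $\{\ell\le\frac23\}$ and $\{\ell\ge-\frac23\}$ respectively, and to insert
the graph of $\chi_+u_++\chi_-u_-$ over $|\ell|\le\frac23$.

\begin{proposition}\label{link}
The inserted graph solves the Willmore equation up to $O^*(\e^{3/4})$. Joining changes
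the total energy by $I(\gamma)+O^*(\e^{7/6})$. Here $I=O^*(\e)$ satisfies
\begin{equation}\label{inv}
I(R_{-\theta/N_-}\gamma R_{\theta/N_+})=I(\gamma)=I(\gamma R_{2\pi/N_+})
\end{equation}
and, with a constant $c_*\ne0$ and convergence in $C^\infty_{loc}(\C^3)$,
\begin{equation}\label{asym}
I(\exp(X_a/N))=c_*\,q^{N_++N_-}\big(\re\Phi_{N_+-N_-}(a)+o(1)\big).
\end{equation}
The entire functions $\Phi_n$ are given in terms of Bessel functions by
$$\Phi_n(a_1,y\cos\varphi,y\sin\varphi)=e^{-a_1+\ii n\varphi}J_{-n}(y).$$
\end{proposition}

\begin{pf}
For $|\ell|\ge\frac12$ the graph differs from an exact solution by $O^*(\e^{3/4})$. For
$|\ell|\le\frac12$ every error term contains both $u_+$ and $u_-$, so it is $O^*(\e)$.

Replace first $u_\pm$ by $\chi_\pm u_\pm$ in the two surfaces separately. As they are
critical, the energy changes by $O^*(\e^{3/2})$. The discs on which $\chi_\pm=0$ are now
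round and carry no energy. Superposition then adds
$$\int\ip{\hs(\chi_+u_+),\hs(\chi_-u_-)}$$
and terms which are at least cubic and contain both functions. The latter are
$O^*(\e^{7/6})$, since $|\ell|\le\frac23$. With the same error we may replace $u_\pm$ by
their leading terms from (\ref{wingeq}). This defines $I$.

Write $\gamma^{-1}(\zeta)=(m_1\zeta+m_2)/(m_3\zeta+m_4)$ with determinant $1$, and
$Z=q\gamma^{-1}(\zeta)$. Taking the conformal factor into account, the leading terms are
$N^{-2}c_\pm\im f_\pm$, where the real numbers $c_\pm$ have non-zero limits and
\begin{align*}
f_+&=Z^{N_+}\big((N_++1)|m_3\zeta+m_4|^2+(N_+-1)q^2|m_1\zeta+m_2|^2\big),\\
f_-&=(q/\zeta)^{N_-}\big((N_-+1)|\zeta|^2+(N_--1)q^2\big).
\end{align*}
Both have the form $f_\pm=A_\pm+\bar\zeta B_\pm$ with $A_\pm,B_\pm$ holomorphic. After
integration by parts, the complex bilinear extension of our pairing is
$$\Omega(f,f')=8\int(\chi_+f)_{\bar\zeta\bar\zeta}\,(\chi_-f')_{\zeta\zeta}.$$
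For $f=f_+$ the first factor is supported where $\chi_-=1$. Hence
$\Omega(f_+,\bar f_-)=0$, and by Stokes' theorem
$$
\Omega(f_+,f_-)=\frac4\ii\oint_{|\zeta|=1}(A_+'B_-'-B_+'A_-')\,d\zeta,\qquad
I=-\frac{c_+c_-}{2N^4}\re\Omega(f_+,f_-).
$$
Up to a rotation of $\zeta$, the first substitution in (\ref{inv}) multiplies $f_\pm$ by
$e^{\mp\ii\theta}$. The second leaves them unchanged. This proves (\ref{inv}). For
$\gamma=\exp(X_a/N)$ the integrand equals
$$
-N^4q^{N_++N_-}\,\zeta^{N_+-N_--1}\,e^{-X_a\log\zeta}\,\big(1-q^4+O(1/N)\big).
$$
Now (\ref{xlog}) and Bessel's integral give (\ref{asym}).
\end{pf}

\section{Construction of solutions}

\subsection{Preparation}

\begin{definition}
Let $4\le k\le N$, and let $N_j\in\{N,N+1\}$ for $j\in\mathbb Z/k$. A \emph{chain} is a
family $F=(F_j)\in G^{\mathbb Z/k}$ with $F_0=1$ and
$$F_j=F_{j-1}\tau\gamma_j,\qquad\gamma_j\in G_S .$$
Its spheres are $S_j=F_jS=F_{j-1}\tau S$. It is \emph{admissible}, with respect to a fixed
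constant $C_0$, if the following hold.
\begin{itemize}
\item Each $\gamma_j$ has distance less than $C_0/N$ from $\{R_\theta\}$.
\item The conformal factor of each $F_j$ on $\{|x|\le4\}$ lies in $(1/C_0,C_0)$.
\item Balls bounded by non-consecutive spheres have distance greater than $1/C_0$.
\end{itemize}
\end{definition}

The \emph{block} $F_j\Xi_{N_j}$ approximates $S_j\cup S_{j+1}$. Joining consecutive blocks
over their common sphere, we get a closed embedded surface $\Sigma_F\subset\R^3$. It has a
tubular neighbourhood of width $c/N$, and its genus is $1+\sum(N_j-1)$. Let $I_j$ be the
function of Proposition~\ref{link} for $N_-=N_{j-1}$, $N_+=N_j$. In Section~3 we prove

\begin{proposition}\label{reduce}
For large $N$ the admissible chains form a smooth manifold, with charts of size $N^{-C}$
whose derivatives are $O^*(1)$. For each such chain there is a normal graph
$\tilde\Sigma_F$ of size $O^*(\e^{3/4})$ over $\Sigma_F$ with
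\begin{equation}\label{red}
W(\tilde\Sigma_F)=\sum W(\xi_{N_j})+\sum I_j(\gamma_j)+O^*(\e^{7/6}).
\end{equation}
If $F$ is a critical point of this function, then $\tilde\Sigma_F$ is a Willmore surface.
\end{proposition}

Given the genus $g$, set $k=\lfloor g^{1/3}\rfloor$ and $h=1/k$, and write
$g-1=k(N-1)+k'$ with $0\le k'<k$. Then $Nh^2\to1$. Let $N_j=N+1$ for $1\le j\le k'$ and
$N_j=N$ otherwise, so that $\Sigma_F$ has genus $g$. It is enough to prove
Theorem~\ref{main} along a subsequence of any given sequence of genera. So we may assume
$k'/k\to t_0$. Put $d(t)=2$ for $t<t_0$ and $d(t)=0$ for $t\ge t_0$.

\subsection{The balancing equations}

Let $\sD$ be the dilation by $h$, and $\tilde F_j=\sD F_j\sD^{-1}$. By Lagrange's rule,
$\sum I_j$ is critical among all $(\gamma_j)$ with a given product
$F_k=\tau\gamma_1\cdots\tau\gamma_k$ if there is $\mu\in\g$ such that
\begin{equation}\label{lag}
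\frac{d}{ds}\Big|_{0}I_j(\gamma_j\exp sX_a)=c_*\e Nh\,(\mu,\Ad_{\tilde F_j\sD}X_a)
\qquad(a\in\C^3,\ 1\le j\le k).
\end{equation}
The factor in front only normalizes $\mu$, which is the force carried by the chain.
Write $\gamma_j=\exp(X_{a(j)}/N)$, and for $F\in G$ put
$$V(F,\mu)=(\Ad_F^{-1}\mu)(0)\in\R^3 .$$
We have $h\,\Ad_\sD X_a=\sK_{\re a}+O(h)$. So by (\ref{asym}), the equations (\ref{lag})
and the relation between consecutive frames read
\begin{eqnarray}
q^{N_{j-1}+N_j-2N}\,\nabla\Phi_{N_j-N_{j-1}}(a(j))&=&V(\tilde F_{j-1},\mu)+o(1),\label{rec1}\\
\tilde F_{j-1}^{-1}\tilde F_j&=&\exp h\big(\sP+\sK_{\re a(j)}+o(1)\big).\label{rec2}
\end{eqnarray}
The errors are functions of $(a(j),\tilde F_{j-1},\mu)$ tending to zero in $C^\infty_{loc}$.

We now invert $\nabla\Phi_n$ on real vectors
$$V=|V|(\cos\beta\,e_1+\sin\beta\,{\bf n}),\qquad 0<\beta<\pi,\quad {\bf n}\perp e_1,\quad|{\bf n}|=1.$$
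For $a=a_1e_1+y{\bf n}$ we have $\nabla\Phi_0=-e^{-a_1}(J_0(y)e_1+J_1(y){\bf n})$. For real
$y$ write $J_0+\ii J_1=e^{\alpha+\ii\vartheta}$ with $\vartheta(0)=0$. Then
$$
\vartheta'=1-\frac{\sin2\vartheta}{2y}>0,\qquad
\alpha=-\tfrac12\log|y|+O(1)\quad(|y|\to\infty).
$$
(For $|y|\le\frac12$, positivity follows from $0<J_1/y<J_0$.) For $m\in\mathbb Z$ define
$$
y_m(\beta)=\vartheta^{-1}(\beta+m\pi),\qquad
\sigma_m(V)=\big(\alpha(y_m)-\log|V|\big)e_1+y_m{\bf n}.
$$
Then $a=\sigma_m(V)+(d\log q+\pi\ii(m+1))e_1$ solves $q^d\nabla\Phi_0(a)=V$. We call this the
\emph{$m$-th branch}. Being a smooth right inverse, it is a non-degenerate solution. Also
$\sigma_m=\nabla\Psi_m$, where $\Psi_m$ is the real part of the Legendre transform of
$\Phi_0$ on this branch.

At most two links have $N_j\ne N_{j-1}$. For them we need one non-degenerate solution of
$q\nabla\Phi_{\pm1}(a)=V$. Let $y=2\pi m+y'$ with $m\to\infty$, and use the asymptotics of
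$J_1$. After absorbing a scalar factor in $e^{-a_1}$ and shifting $y'$, the map
$\nabla\Phi_{\pm1}$ converges to
$$(a_1,y',\varphi)\mapsto-e^{-a_1}(\cos y',\ \sin y'\cos\varphi,\ \sin y'\sin\varphi).$$
This map is locally biholomorphic where $\sin y'\ne0$. So a fixed large $m$ gives such a
solution.

If near $j=tk$ we use the $m$-th branch with frequency $w_m(t)$, the recursion is an Euler
scheme for
\begin{equation}\label{ode}
F^{-1}\dot F=\sP+\sK_b,\qquad b=\sum_mw_m(t)\,\sigma_m(V(F,\mu))+d(t)\log q\;e_1 .
\end{equation}
Together with $\dot\mu=0$, this is the Hamiltonian system on $T^*G=G\times\g$ of the
left-invariant function
$$\mathcal H=(\mu,\Ad_F\sP)+\sum w_m(t)\Psi_m(V)+d(t)\log q\;\ip{V,e_1}.$$
It is also invariant under $F\mapsto FR_\theta$.

\subsection{Knotted solutions of the limit equation}

\begin{proposition}\label{limit}
For any knot $K$ there are $\mu_0\in\g$, finitely many piecewise continuous weights
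$w_m(t)\ge0$ with sum $1$, and a solution of (\ref{ode}) with $\mu=\mu_0$, $F(0)=1$ and
$F(1)=R_{\theta_0}$, such that\\
\hspace*{3mm} 1. $\Gamma(t)=F(t)(0)$ is a smooth closed embedded curve in $\R^3$ of type $K$
which lies in no sphere or plane, and $V$ is never parallel to $e_1$;\\
\hspace*{3mm} 2. the end-point map $E:\mu\mapsto F(1)$, taken with $F(0)=1$ and these
weights, has rank $9$ at $\mu_0$.
\end{proposition}

\begin{pf}
\emph{The condition on the curve.} Any regular closed curve $\Gamma(t)$, $t\in\R/\mathbb Z$,
has a frame with $F(t)(0)=\Gamma(t)$ and $F^{-1}\dot F=\sP+\sK_{b(t)}$. Indeed, a gauge
transformation by similarities normalizes the constant part of $F^{-1}\dot F$. One by
$\exp\sK$ reduces the linear part to a multiple of $\sR$, and a variable rotation $R_\theta$
removes this. The frame is unique up to a constant rotation, so $F(1)=F(0)R_{\theta_0}$.

The map $F(t)$ takes the $e_1$-axis to the osculating circle. So $\Ad_F\sR$ is the rotation
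about that circle. The quadratic part of this field is $\pm\kappa\sK_B$, where $\kappa$ is the
curvature and $B$ the binormal. Write $\R^3=\C\times\R$, let $e=(0,1)$, and let $\mu_0$ be a
positive multiple of the constant field $e$. Then $\beta$ is the angle between $\dot\Gamma$
and $e$, and $(\mu_0,\Ad_F\sR)$ is a constant multiple of $\kappa\ip{B,e}$. Moreover
$$\frac d{dt}(\mu_0,\Ad_F\sR)=\pm\ip{V,e_1\times b}.$$
Hence $b$ lies in the plane of $e_1$ and ${\bf n}$, as (\ref{ode}) requires, if
$\kappa\ip{B,e}\equiv1$. This identity holds for every curve of the form
\begin{equation}\label{curve}
\frac{d\Gamma}{d\varphi}=\sin^2\beta\,(e^{\ii\varphi}\sin\beta,\ \cos\beta),
\qquad\beta=\beta(\varphi)\in(0,\pi).
\end{equation}

\emph{The knot type.} By Alexander's theorem, $K$ is a closed braid $\Gamma_0$. We may take it
$C^2$-close to a multiply covered horizontal circle of radius $\frac12$, and lying in no sphere
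or plane. Parametrize it by the tangent angle of its projection. Then
$d\Gamma_0/d\varphi=(p_1e^{\ii\varphi},p_2)$ with $(p_1,p_2)$ near $(\frac12,0)$. This point is
interior to the triangle with vertices $\sin^2\beta(\sin\beta,\cos\beta)$,
$\beta=\frac\pi6,\frac\pi2,\frac{5\pi}6$. Let $\beta(\varphi)$ switch rapidly between these three
values, in the proportions given by the barycentric coordinates of $(p_1,p_2)$, and smooth the
jumps. Then (\ref{curve}) gives a curve $\Gamma$ uniformly close to $\Gamma_0$.

We may prescribe $\beta$ on two very short intervals. We do so in such a way that $\Gamma$
contains two \emph{circular arcs} in non-parallel planes, neither horizontal nor vertical, with
$\beta\ne\frac\pi2$ and $d\beta\ne0$ along them.

To close $\Gamma$, carry out the construction for
$(p_1+v_1\cos\varphi+v_2\sin\varphi,\ p_2+v_3)$, continuously in $v$ in a small ball of $\R^3$.
The period is uniformly close to an invertible linear function of $v$. By Brouwer's theorem it
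has a zero. Every convex combination of $\Gamma$ and $\Gamma_0$ has horizontal velocity in
$\R_+e^{\ii\varphi}$, so it is regular and injective on parameter intervals of length $1$. Being
close to $\Gamma_0$, it is embedded. Thus $\Gamma$ has type $K$, and it lies in no sphere or plane.

Choose the smooth parameter $t$ so that on neither circular arc is the speed an analytic function
of arc length. The point $F(0)(\infty)$ moves along the osculating circle as we change the 2-jet of
the parameter at $0$. So we can also arrange $F(0)(\infty)\notin\Gamma$. At the end of the proof we
apply $F(0)^{-1}$ to everything, which makes $F(0)=1$.

\emph{The weights.} As $m\to\pm\infty$ we have $y_m\to\pm\infty$, while $\alpha(y_m)\to-\infty$
logarithmically. So every point $(y,\alpha)$ with $\alpha<\alpha(y_0)$ is interior to the convex hull
of finitely many points $(y_m,\alpha(y_m))$. Take $\mu_0$ so small that
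$$b_1+\log|V|-d\log q<\alpha(y_0)\quad\mbox{for all }t.$$
By compactness, for every large $m_0$ there are piecewise continuous weights $w_m(t)\ge c>0$,
$|m|\le m_0$, with sum $1$, for which $F$ solves (\ref{ode}).

\emph{Jacobi fields with $\delta\beta=0$.} Call a solution $(\delta F,\delta\mu)$ of the linearized
system a Jacobi field. The symmetries give the Jacobi fields $(YF,[Y,\mu_0])$, $Y\in\g$, and
$(F\sR,0)$. We claim that a Jacobi field with $\delta\beta=0$ on both circular arcs is a combination
of these.

On such an arc $b\parallel e_1$, that is $\sum w_my_m=0$. Therefore
\begin{equation}\label{db}
\delta b=-(\delta\log|V|)\,e_1 .
\end{equation}
Subtract $(YF,[Y,\mu_0])$ so that $\delta F$ vanishes at one point of the arc, and put
$\hat\mu=\delta\mu-[Y,\mu_0]$. By (\ref{db}), the remaining variation takes place in the group
${\rm PSL}(2,\R)$ generated by $\sP$ and $\sK_{e_1}$. It is thus a reparametrization
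$\delta s=\phi(s)$, where $s$ is the coordinate in a M\"obius chart taking the circle to the
$e_1$-axis. In this chart $V=\sqrt2\,\mu_0(s)/\dot s$, and $b_1$ is a non-zero multiple of the
Schwarzian derivative of $s(t)$. Hence
$$
\delta V=\sqrt2\,\dot s^{-1}(\hat\mu+\phi\mu_0'-\phi'\mu_0),\qquad
\delta b_1={\rm const}\cdot\dot s^2\phi'''.
$$
Since $d\beta\ne0$, the equation $\delta\beta=0$ determines $\phi$ as an analytic function of $s$. By
(\ref{db}), $\dot s^2\phi'''$ is analytic too. As $\dot s$ is not, $\phi'''=0$. After changing $Y$ we
therefore have $\delta F=YF$ on the arc.

Now $\delta|V|=\delta\beta=0$. In the original Euclidean picture this says $\hat\mu=\lambda\,T\times e$
along the arc, where $T$ is the unit tangent and $\lambda$ is a function. The components of a conformal
Killing field in the Frenet frame of a circle are trigonometric polynomials of degree at most one. The
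principal normal component of $T\times e$ is a non-zero constant, and its binormal component has degree
exactly one. So $\lambda$ is constant. Let $\sR'=\Ad_F\sR$ be the rotation about the circle. Along the
circle $[\sR',e]=\pm T\times e$, and only the multiples of $\sR'$ vanish there. Thus
$$\delta\mu=[Y+\lambda_1\sR',\mu_0]+\lambda_2\sR'$$
with constants $\lambda_1,\lambda_2$. A bracket with a constant field has no quadratic part. So the
quadratic part of $\delta\mu$ is $\pm\lambda_2\kappa\sK_B$. The same holds for the second arc, whose
binormal is not parallel to the first. Hence $\lambda_2=0$. With $Y'=Y+\lambda_1\sR'$, our Jacobi field
equals $(Y'F-\lambda_1F\sR,[Y',\mu_0])$ on the arc, and therefore everywhere. This proves the claim.

The Jacobi fields of this form with $\delta F(0)=0$ make up a line $\mathcal L$. They satisfy
$\delta F(1)=0$, so $\mathcal L\subset\ker dE$.

\emph{Non-degeneracy.} We have $dy_m/d\beta=(1-\sin2\beta/2y_m)^{-1}$. For $\beta\ne\frac\pi2$ the four
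sequences
$$1,\qquad y_m,\qquad\alpha(y_m),\qquad dy_m/d\beta$$
are linearly independent, as their behaviour for $m\to\infty$ shows. For large $m_0$ we can thus find
continuous functions $w_m'(t)$ on the two closed arcs which annihilate the first three sequences but not
the fourth. Put $w'_m=0$ elsewhere, and $\mathcal H'=\sum w_m'\Psi_m(V)$. Then $d\mathcal H'=0$ along our
solution. On the arcs the differential of $\sum w'_m\sigma_m$ is $d\beta$ times a non-zero vector. It is
symmetric, so the Hessian of $\mathcal H'$ is a non-zero multiple of $(\delta\beta)^2$. We choose the
signs so that the multiple is positive.

Replace $w_m$ by $w_m+\lambda w_m'$. The solution is unchanged. The linearized flow takes
$\{\delta F(0)=0\}$ to a Lagrangian subspace $\Lambda_\lambda$ at time $1$, and $\ker dE$ corresponds to
its intersection with the Lagrangian subspace $\{\delta F(1)=0\}$. Let $\varpi$ be the symplectic form.
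For a Jacobi field $\xi_\lambda$ with fixed initial value,
$\frac d{dt}\varpi(\xi,\partial_\lambda\xi)=\pm{\rm Hess}\,\mathcal H'(\xi,\xi)$. So the crossing form
\cite{rs} at $\lambda=0$ is $\pm\int_0^1{\rm Hess}\,\mathcal H'(\xi,\xi)\,dt$. By the claim, it is
semi-definite on $\ker dE$ with kernel $\mathcal L$. In a chart of the Lagrangian Grassmannian, the
intersection is the kernel of a symmetric matrix, and the crossing form is the derivative of that matrix
on its kernel. Hence for small $\lambda\ne0$ the space $\ker dE$ is one-dimensional.
\end{pf}

\subsection{Closing the chain}

Fix the data of Proposition~\ref{limit}. Choose branches $m_j$ such that
$$h\,\#\{j\le tk:\ m_j=m\}\ \to\ \int_0^tw_m\qquad\mbox{uniformly in }t.$$
At the two exceptional links use the solutions found for $\Phi_{\pm1}$. Starting from $F_0=1$ and $\mu$
near $\mu_0$, the implicit function theorem solves (\ref{rec1}) and (\ref{rec2}) exactly, one step at a
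time, with bounded $a(j)$. By averaging and Gronwall's inequality, $\tilde F_j$ stays within $o(1)$ of the
solution of (\ref{ode}) at time $jh$, and so do its $\mu$-derivatives. The exceptional links contribute
only $O(h)$. In particular $E_N:\mu\mapsto\tilde F_k$ converges to $E$ in $C^1$ near $\mu_0$.

There are ten closing conditions and the rank is nine. The last condition comes from a conservation law.
Differentiating (\ref{inv}) and using (\ref{lag}) shows that $(\mu,\Ad_{\tilde F_j}\sR)/N_j$ is independent
of $j$. Choose $\theta_N\in2\pi\mathbb Z/N$ with $\theta_N\to\theta_0$, and write
$E_N(\mu)=\exp(Y_N(\mu))R_{\theta_N}$. Then
\begin{equation}\label{cons}
(\mu,\Ad_{\exp Y_N(\mu)}\sR)=(\mu,\sR).
\end{equation}
The functional $l(Y)=(\mu_0,[Y,\sR])$ is non-zero, because $\mu_0(0)=V(0)$ is not parallel to $e_1$. Write
$\g=\ker l\oplus\R Y_0$. By (\ref{cons}), the differential of $\lim Y_N$ at $\mu_0$ maps into $\ker l$. It
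maps onto $\ker l$, since its rank is $9$. So there are $\mu_N\to\mu_0$ with $Y_N(\mu_N)=\lambda_NY_0$ and
$\lambda_N\to0$. Now (\ref{cons}) reads $\lambda_N(l(Y_0)+o(1))=0$. Hence $F_k=R_{\theta_N}$.

Replace $\gamma_k$ by $\gamma_kR_{-\theta_N}$, which does not affect $I_k$. We obtain a chain which is
critical for $\sum I_j$. The sphere $\sD S_j$ has centre $\tilde F_j(0)+O(h^2)$ and radius
$h(|\dot\Gamma(jh)|/\sqrt2+o(1))$. Moreover
$$\tilde F_{j+1}(0)-\tilde F_j(0)=h(\dot\Gamma(jh)+o(1)).$$
Since $\Gamma$ is embedded and $2>\sqrt2$, the chain is admissible for a fixed $C_0$.

By (\ref{inv}), the action $F_j\mapsto R_{-\theta/N}F_jR_{\theta/N_j}$ produces a closed curve $\mathcal O$
of admissible critical chains. Its speed is at least $N^{-C}$, because $y_m\ne0$. We claim that the Hessian
of $\e^{-1}\sum I_j$ on the normal spaces of $\mathcal O$ has inverse of norm $\lesssim1$. By symmetry it
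suffices to check this at the chain just found. Let $\xi$ be a tangent vector whose image under the Hessian
has norm at most $1$. Then for some $\delta\mu$ the pair $(\xi,\delta\mu)$ solves the linearization of
(\ref{rec1}) and (\ref{rec2}) with inhomogeneous terms $\lesssim1$. Each of the $k$ steps amplifies errors
by a factor $1+O(h)$. So $\xi$ differs by $\lesssim1$ from the variation generated by $\delta\mu$. As $\xi$
fixes $F_k$, we get $|dE_N(\delta\mu)|\lesssim1$. Now $dE_N$ has nine singular values bounded away from
zero, and its kernel generates $T\mathcal O$. Hence ${\rm dist}(\xi,T\mathcal O)\lesssim1$, as claimed.

We finish by the perturbation argument of \cite{ace}. After subtracting a constant and dividing by $\e$,
the function (\ref{red}) is $\e^{-1}\sum I_j+O^*(\e^{1/6})$, and $\e^{1/6}$ is smaller than any power of
$1/N$. So its restriction to each normal disc of $\mathcal O$ of radius $N^{-C}$ has a unique critical
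point. These points form a smooth closed curve transverse to the discs. A maximum of (\ref{red}) on this
curve is a critical point. By Proposition~\ref{reduce} it gives an embedded Willmore surface
$\Sigma=\tilde\Sigma_F$ of genus $g$.

\subsection{Conclusion and comments}

\begin{pf}[Proof of Theorem~\ref{main}:]
After a rotation, the balls bounded by the spheres $\sD S_j$ form a thin solid torus around a curve
isotopic to $\Gamma$. The surface arises from these spheres by inserting a Scherk tower with $N_j$ periods
along each circle $S_j\cap S_{j+1}$. So its inner side consists of $k$ cells, formed by the points lying in
exactly one ball, and consecutive cells are connected by $N_j$ parallel tunnels. This is a regular
neighbourhood of the graph obtained from a fine polygon inscribed in $\Gamma$ by replacing the $j$-th edge
with $N_j$ parallel edges. It is therefore a solid tube around $K$ with $\sum(N_j-1)=g-1$ trivial handles.

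Suppose that, for infinitely many of our surfaces, an open part is isothermic or minimal in a space form.
Umbilics are nowhere dense by analyticity. By Thomsen's theorem, the mean curvature spheres on some open set
then lie in a hyperplane of $\R^{4,1}$. By analyticity all of them do. Over the equator of $S_j$, the mean
curvature sphere is exponentially close to $S_j$. The spheres $\sD S_j$ shrink to the points of $\Gamma$. So
a limit of the corresponding hyperplanes contains the null lines of all points of $\Gamma$. Then $\Gamma$ lies
in a sphere or plane, contrary to Proposition~\ref{limit}.
\end{pf}

Together with its dual surface \cite{bryant}, which may have branch points, each $\Sigma$ gives a closed
solution of Blaschke's problem that belongs to the Willmore class only. From (\ref{red}) and the
Gauss--Bonnet theorem, $\int_\Sigma H^2=(4\pi+o(1))g^{1/3}$ in $\R^3$. The proof gives no explicit bound for
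the first admissible genus. In particular it does not decide whether there are knotted Willmore tori.

\section{Reduction to finite dimensions}

\begin{pf}[Proof of Proposition~\ref{reduce}:]
\emph{The space of chains.} Each $F_j$ is the product of a translation of length $O(k)$ and an element of a
fixed compact set. So $\|\Ad_{F_j}^{\pm1}\|\lesssim1$. Let $\g_j$ be the Lie algebra of the stabilizer of
$S_j$. Its orthogonal complement is $S_j\wedge\R^{4,1}$. The vectors representing $\tau^{-1}S$, $S$ and
$\tau S$ are linearly independent, and so
\begin{equation}\label{span}
\g_1+\g_2+\g_3=\g
\end{equation}
with uniform bounds. Hence the constraint $\tau\gamma_1\cdots\tau\gamma_k=1$ can be solved for ten of the
coordinates of $(\gamma_1,\gamma_2,\gamma_3)$. This gives the charts.

Variations of the chain, together with global M\"obius motions, are given by the families
$(X_j)\in\g^{\mathbb Z/k}$ with $X_j-X_{j-1}\in\g_j$. Let $\mathcal T$ be the space of the resulting normal
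variations of $\Sigma_F$. Cut $\Sigma_F$ along the equators $\ell=0$ into $k$ pieces. Up to an exponentially
small deformation, the $j$-th piece is the $j$-th block with two \emph{caps} removed. These lie over
$\{\ell<0\}\subset S_j$ and $\{\ell>0\}\subset S_{j+1}$. The adjacent parts of the piece with
$|\ell|\le\frac12$ are its \emph{collars}.

On the $j$-th piece, an element of $\mathcal T$ equals $X_j^\perp+O(e^{-cN})\max_i|X_i|$. On a cap and its
collar, $X_j^\perp$ is exponentially close to an element of $\ker\hs$, so its size on the collar controls its
size on the cap. By Proposition~\ref{stable}, $\max|X_j|$ and all the usual norms on $\mathcal T$ are therefore
equivalent up to factors $N^C$.

\emph{The linear estimate.} Let $Q_F$ be the second variation of $W$ for normal graphs over $\Sigma_F$. We show
that
\begin{equation}\label{coer}
\|u\|_{H^2}^2\lesssim Q_F(u)\qquad\mbox{if $u$ is $L^2$-orthogonal to }\mathcal T .
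\end{equation}
Normalize $\|u\|_{H^2}=1$. In a flat chart, all third derivatives of a real function are combinations of
derivatives of $u_{\zeta\zeta}$ and $u_{\bar\zeta\bar\zeta}$. So Korn's inequality holds on a fixed annulus: the
$H^2$-distance of $u$ from $\ker\hs$ is at most $C\|\hs u\|_{L^2}$. We can thus extend $u$ from the $j$-th piece
to a function $u_j$ on the whole block, with bounded $H^2$-norm and
$$
e_j:=\int_{\rm caps}|\hs u_j|^2\ \le\ C_1e_j',\qquad e_j':=\int_{\rm collars}|\hs u|^2 .
$$
Over the caps and the joints, all surfaces concerned are exponentially close to round spheres. So there the
density of the second variation is $|\hs u|^2$, up to exponentially small coefficients. If $Q_j$ denotes the
second variation of the $j$-th block, it follows that
$$Q_F(u)=\sum\big(Q_j(u_j)-e_j\big)+O(e^{-cN}).$$
Both $Q$ and $\int|\hs u|^2$ are M\"obius invariant as functions of the normal field. Proposition~\ref{stable}
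therefore gives $X_j\in\g$ with $|X_j|\lesssim1$ and
$$
\|u_j-X_j^\perp\|_{H^2}^2\lesssim Q_j(u_j),\qquad
(1-\eta)(e_j+e_j')\le Q_j(u_j)+O(e^{-cN}).
$$
Choose $\eta$ with $(1-\eta)(1+1/C_1)>1$. Then $e_j\le(1-c)Q_j(u_j)+O(e^{-cN})$, and hence
$$M^2:=\sum Q_j(u_j)\le CQ_F(u)+O(e^{-cN}).$$
Apply Korn's inequality on the union of the two collars over $S_j$. There $u$ is close to a single element of
$\ker\hs$. It is also close to $X_{j-1}^\perp$ on one collar and to $X_j^\perp$ on the other. Hence
${\rm dist}(X_j-X_{j-1},\g_j)\lesssim M+e^{-cN}$. Project these differences to $\g_j$, and use (\ref{span}) to
make their sum zero again. This produces $\psi\in\mathcal T$ with $\|u-\psi\|_{H^2}\lesssim M+e^{-cN}$. Since
$u\perp\psi$, we have $\|\psi\|_{H^2}\lesssim\|\psi\|_{L^2}\le\|u-\psi\|_{L^2}$. Thus $1\lesssim M+e^{-cN}$, which
proves (\ref{coer}).

\emph{The non-linear equation.} Let $\mathcal E_F(u)$ be the $L^2(\Sigma_F)$-gradient of the energy of the normal
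graph of $u$. By Proposition~\ref{link}, $\mathcal E_F(0)=O^*(\e^{3/4})$. We solve
\begin{equation}\label{proj}
\mathcal E_F(u)\in\mathcal T,\qquad u\perp\mathcal T .
\end{equation}
The linearization is self-adjoint and elliptic of fourth order. By (\ref{coer}) and Schauder estimates at the
scale $1/N$, the projected linearization has an inverse $C^{0,1/2}\to C^{4,1/2}$ of norm $\lesssim1$. On a ball
$\|u\|_{C^{4,1/2}}\le N^{-C}$, each derivative of $\mathcal E_F(u)$ with respect to $(F,u)$ is $\lesssim1$. Here
nearby surfaces $\Sigma_F$ are parametrized as graphs over a fixed one. The contraction principle gives a solution
$u_F$ of (\ref{proj}) of norm $\lesssim\e^{3/4}$, depending smoothly on $F$. Differentiating (\ref{proj}) and using
elliptic regularity gives $u_F=O^*(\e^{3/4})$. Its graph $\tilde\Sigma_F$ is embedded, and
$W(\tilde\Sigma_F)=W(\Sigma_F)+O^*(\e^{3/2})$. So (\ref{red}) follows from Proposition~\ref{link}.

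Finally let $F$ be critical. The first variation of $W$ at $\tilde\Sigma_F$ vanishes along the variations of the
chain. By invariance it also vanishes along $\g$. Written as variations of graphs over $\Sigma_F$, these
directions form a space within angle $\lesssim\e^{3/4}$ of $\mathcal T$. So $\mathcal E_F(u_F)\in\mathcal T$ is
orthogonal to that space, and must be zero.
\end{pf}

\section*{Appendix: the spectrum of Lawson's surfaces}

Kapouleas and Wiygul \cite{kw1} determined the index and nullity of $L$ on $\xi_N$; for Willmore stability of
minimal surfaces see also \cite{kuw}. Proposition~\ref{stable} needs the size of the spectral gaps, which we obtain
by a blow-up argument. We shall find that, besides the eigenvalues $0$ and $-2$ coming from $\mathcal N$, the
interval $[-3,1]$ contains just one eigenvalue, asymptotic to $6/N$. It belongs to the change of angle between the
wings, the deformation studied in \cite{hht2}.

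We pass to subsequences freely, and set $\rho=0$ on the core. Let $\nu$ be the unit normal, with components
$\nu_z\in\C$, $\nu_1$, $\nu_2$. On $\mathcal S$ we have $\nu_1=\tanh x_2$ and $\nu_2=\tanh x_1$. For any function
$U$ with values in $\R^4$, or in its complexification,
\begin{equation}\label{LV}
-L\ip{U,\nu}=\ip{\Delta U+2U,\nu}+2\ip{dU,d\nu}.
\end{equation}
A function has \emph{type $m$}, where $|m|\le N/2$, if the rotation $s\mapsto s+2\pi/N$ multiplies it by
$e^{2\pi\ii m/N}$.

\medskip
\emph{Step 1: the wings.} Let $Lu=\lambda u$ with $|\lambda|\le3$, let $u$ have type $m$, and suppose
$|u|\le M(1+\rho)$. In the coordinates $(\rho,Ns)$ the equation reads
$$\Delta_{\rm flat}u+(2+\lambda)N^{-2}\cosh^{-2}(\rho/N)\,u=O(Me^{-\rho}).$$
All Fourier modes other than $e^{\ii ms}$ have frequency at least $\frac12$. So their sum is $O(Me^{-\rho/3})$, by
the maximum principle for its $L^2$-norm on circles. The equation for the remaining mode has a particular solution
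$O(Me^{-\rho})$, found by integrating from infinity. Hence on each wing, with derivatives,
\begin{equation}\label{mode}
u=p(\rho)e^{\ii ms}+O(Me^{-\rho/3}),
\end{equation}
where $pe^{\ii ms}$ is a regular solution of $\Delta+2+\lambda=0$ on the hemisphere.

\medskip
\emph{Step 2: Scherk's surface.} Let $u$ be a bounded Jacobi field on $\mathcal S$ which the period $2\pi e_3$
multiplies by $e^{\ii\theta}$. We claim that $u=\ip{a,\nu}$ with $a\in\C^3$. In particular $u=0$ if
$e^{\ii\theta}\ne1$.

As in \cite{mr} we use the Gauss map. It identifies one period of $\mathcal S$ with $S^2$ minus four points of the
equator, and the equation becomes $\Delta u+2u=0$. If $e^{\ii\theta}=1$, the singularities are removable and we are
done. Otherwise $u$ is a pair of functions on the two hemispheres. Their Cauchy data match on two of the four arcs,
and match up to the factor $e^{\ii\theta}$ on the other two. By a cut-off argument, $u$ lies in the null space of the
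form $\int|\nabla v|^2-2|v|^2$ on $H^1$ pairs with such matching values. This form is positive on non-zero pairs with
mean zero on both hemispheres. Indeed, equality in Poincar\'e's inequality requires linear functions of
$\nu_1,\nu_2$, and these cannot match. So a space on which the form vanishes has dimension at most two. It vanishes
on the span of $u$ and the pairs $(c'\nu_3,c''\nu_3)$. Hence $u$ is such a pair, and the matching of normal
derivatives gives $u=0$.

\medskip
\emph{Step 3: the angle.} Call a function \emph{symmetric} if it is invariant under the reflections in (a). By the
Fredholm alternative there is a symmetric $\Theta\ne0$ for which $L\Theta=\delta$ is constant. Step~1 applies to
$\Theta+\delta/2$, with $M=|\delta|+\sup|\Theta|/(1+\rho)$, and gives
$$\Theta=B\sin r-\delta/2+O(Me^{-\rho/3}).$$
Normalize $M=1$. Then $B/N\to B_\infty$ and $\delta\to\delta_\infty$, and $\Theta$ converges to a symmetric Jacobi
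field $\Theta_\infty$ on $\mathcal S$, asymptotic to $B_\infty\rho-\delta_\infty/2$. It is not zero, for otherwise the
expansion would give $M\to0$. Now
$$x_1\tanh x_1+x_2\tanh x_2-2=\sum_{i=1,2}(\nu_i\,{\rm artanh}\,\nu_i-1)$$
is a sum of Legendre functions. It is thus a symmetric Jacobi field, asymptotic to $\rho-2$. By Step~2 no non-zero
bounded Jacobi field is symmetric. Hence $B_\infty\ne0$ and $\delta_\infty=4B_\infty$. Normalizing $B=1$ instead, we
have
\begin{equation}\label{angle}
\Theta=\sin r+O(1/N),\qquad|\nabla\Theta|\le C,\qquad L\Theta=\delta,\quad N\delta\to4 .
\end{equation}

\medskip
\emph{Step 4: the limit operator.} Let $\mathbb S$ be the disjoint union of the great spheres $\{x_1=0\}$ and
$\{x_2=0\}$. Away from $\{w=0\}$ we regard normal fields on $\xi_N$ as normal fields on $\mathbb S$, and so as functions
on $\mathbb S$. For every polynomial $\phi$ on $\mathbb S$ there are functions $\phi_N$ on $\xi_N$ which converge
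smoothly to $\phi$ away from $\{w=0\}$, with $\phi_N$ and $L\phi_N$ uniformly bounded.

By symmetry it suffices to treat $\phi=P_0(z,\bar z)+x_2P_1(z,\bar z)$ on the first sphere and $\phi=0$ on the second.
Let ${\rm D}$ be the gradient in $\R^4$, and take
\begin{equation}\label{recov}
\phi_N=P_0\nu_1-x_1\ip{{\rm D}P_0,\nu}+\tfrac12P_1(\Theta+x_2\nu_1-x_1\nu_2).
\end{equation}
The last bracket has bounded gradient and bounded image under $L$. For the first two terms use (\ref{LV}). By the
symmetry of $d\nu$, the term $\ip{dU,d\nu}$ reduces to $-x_1\ip{d({\rm D}P_0),d\nu}$. This is bounded, because
$|w||A|\le C$.

Suppose now $\|u_N\|_{L^2}+\|Lu_N\|_{L^2}\le C$. Testing against the $\phi_N$ shows that the weak limit $u$ lies in
$H^2(\mathbb S)$, and that $Lu_N$ tends weakly to $-\Delta u-2u$. Moreover
$Q(u_N,\phi_N)\to\int_{\mathbb S}\ip{\hs u,\hs\phi}$.

\medskip
\emph{Step 5: concentrated eigenfunctions.} The functions $\psi_0=\ip{\ii z,\nu_z}$, $\psi_1=\nu_z$ and
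$\psi_{-1}=\bar\nu_z$ are eigenfunctions in $\mathcal N\otimes\C$ of types $0,\pm1$. They are $O(e^{-\rho/2})$, and
converge on $\mathcal S$ to non-zero multiples of $\nu_3$. We claim that
\begin{equation}\label{sup}
\sup|u|\le C\|u\|_{L^2}
\end{equation}
for every eigenfunction $u$ which has a type $m$, has eigenvalue $\lambda\in[-3,1]$, and is orthogonal to these three.

Otherwise let $\sup|u|=1$ and $\|u\|_{L^2}\to0$, and put $\omega=|m|/N$. By Step~2, $u\to\ip{a,\nu}$ on $\mathcal S$. If
$|m|\to\infty$, Riccati comparison in (\ref{mode}) gives $p'=-\omega(1+o(1))p$. If moreover $\omega\not\to0$, then $u$
decays uniformly along the wings and $a=0$. This contradicts $\sup|u|=1$. So $\omega\to0$.

We show next that $p\to0$ uniformly. For bounded $m$ this follows from $\|u\|_{L^2}\to0$. For $|m|\to\infty$, let $v$ be
the function (\ref{recov}) with $P_0=e^{-\ii ms}$ and $P_1=0$. Apply Green's formula to $u$ and $v$ on one period of
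$\{\rho\le6\log(1/\omega)\}$. There $(L-\lambda)v=O(m^2)$ by (\ref{LV}), so the interior term is
$O(\omega^2\log(1/\omega))$. Near the boundary, $v$ is $\pm e^{-\ii ms}$ on two wings and $0$ on the other two, up to
$O(e^{-\rho/2})$. By (\ref{mode}) the boundary term is $-4\pi\omega(a_1+o(1))$. Hence $a_1=0$, and likewise $a_2=0$.
Since $|p|$ is decreasing and $p(0)$ tends to $\pm a_1$ or $\pm a_2$, we get $p\to0$.

In both cases, therefore, $u\to a_3\nu_3$, and $a_3\ne0$ because $\sup|u|=1$. For $|m|\le1$ this contradicts
$u\perp\psi_m$. For $|m|\ge2$ put $\sigma=x_1\nu_1+x_2\nu_2$ and $v=e^{\ii ms}(\psi_0+\ii m\sigma)$. This function vanishes
to high order at the poles $z=0$. We have
$$Lv=e^{\ii ms}(-\ii mB_1+m^2B_2+\ii m^3B_3),$$
where, using (\ref{LV}), minimality and $\Delta s=-2\ip{d\log|z|,ds}$,
\begin{align*}
B_1&=-L\sigma+2\ip{ds,d\psi_0}+\psi_0\Delta s
=2\sigma|ds|^2+2\big\langle d\log|z|,\ip{w,d\nu}\big\rangle,\\
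B_2&=\psi_0|ds|^2+2\ip{ds,d\sigma}+\sigma\Delta s,\qquad B_3=\sigma|ds|^2 .
\end{align*}
Here $\sigma$, $B_1$ and $B_3$ are $O(N^{-1}e^{-\rho/2})$. The function $B_2$ is $O(e^{-\rho/2})$, and on $\mathcal S$ it
tends to
$$-\nu_3(1-\nu_3^2)+2\ip{w,\nabla\nu_3},\qquad w=(x_1,x_2,0).$$
Since ${\rm div}_{\mathcal S}\,w=1+\nu_3^2$, the integral of this limit against $\nu_3$ over one period is $-2\int\nu_3^2$.
So $\lambda\int u\bar v=\int u\,\overline{Lv}$ yields $\lambda=-2m^2(1+o(1))<-3$. This contradiction proves (\ref{sup}).

\begin{pf}[Proof of Proposition~\ref{stable}:]
The space $\mathcal N$ is spanned by the real and imaginary parts of $\psi_0,\psi_1$, and of
$$\nu_1,\quad\nu_2,\quad z\nu_1-x_1\nu_z,\quad z\nu_2-x_2\nu_z,\quad x_2\nu_1-x_1\nu_2 .$$
The latter seven real functions have independent limits on $\mathbb S$. By the reflections of $w$ they are orthogonal to
the $\psi_m$. The $\psi_m$ are mutually orthogonal, with norms of order $N^{-1/2}$. Hence
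$|X|\lesssim\|X^\perp\|_{L^2}$.

Let $\mathcal V$ be the spectral subspace of $L$ for $[-3,1]$. The orthogonal complement of the $\psi_m$ in
$\mathcal V\otimes\C$ has an orthonormal basis of eigenfunctions of definite types. By (\ref{sup}) and Step~4, these
converge to orthonormal eigenfunctions of $-\Delta-2$ on $\mathbb S$ with eigenvalues in $[-3,1]$. There are only eight of
those, so $\dim\mathcal V\le11$.

Let $\hat\Theta$ be the projection of $\Theta$ to $\mathcal V$. By (\ref{angle}), both $\Theta-\hat\Theta$ and
$L(\Theta-\hat\Theta)$ are $O(1/N)$ in $L^2$. No non-zero element of $\g$ is invariant under all the reflections, so
$\hat\Theta\perp\mathcal N$. Thus $\mathcal V=\mathcal N\oplus\R\hat\Theta$, and $\hat\Theta$ is an eigenfunction with
eigenvalue
$$\delta\int\hat\Theta\Big/\int\hat\Theta^2=\frac{6+o(1)}N .$$
In particular $Q\ge0$. For $u=t\hat\Theta+v$ with $v\perp\mathcal V$ we obtain
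$$Q(u)\ge ct^2/N+Q(v),\qquad Q(v)\ge c\,(\|v\|_{L^2}^2+\|Lv\|_{L^2}^2).$$
Elliptic estimates now give $\|u\|_{H^2}^2\lesssim Q(u)$.

On $D$ the tensor $\hs\Theta$ is exponentially small. So $t^2\int_D|\hs\hat\Theta|^2\le Ct^2/N^2\le CQ(u)/N$. It remains
to show that $\limsup\int_D|\hs v_N|^2\le1$ whenever $v_N\perp\mathcal V$ and $Q(v_N)=1$. Let $v\in H^2(\mathbb S)$ be the
weak limit. Let $0\le\chi\le1$ be a cut-off function supported in the open hemispheres and equal to $1$ on $D$. For a
polynomial $\phi$ put $\psi=\phi_N+\chi(v_N-v)$. Since $Q\ge0$, Step~4 and Rellich's theorem give
\begin{align*}
1&\ge2Q(v_N,\psi)-Q(\psi)\\
&=\int_{\mathbb S}\big(2\ip{\hs v,\hs\phi}-|\hs\phi|^2\big)
+\int(2\chi-\chi^2)\,|\hs(v_N-v)|^2+o(1).
\end{align*}
Letting $\phi\to v$ in $H^2(\mathbb S)$, we conclude that
$$1\ge\int_D|\hs v|^2+\limsup\int_D|\hs(v_N-v)|^2=\limsup\int_D|\hs v_N|^2 ,$$
as required.
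\end{pf}

\end{document}
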